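\documentclass[reqno, 11pt, a4paper]{amsart}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\HH{\mathbb{H}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\newcommand{\bfR}{\mathbf{R}}
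\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tp}[1]{\,{}^t\!#1}

\begin{document}

\title{Siegel modular forms of degree four\\ and theta constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Siegel modular form of degree $4$ and even weight is a polynomial in the $136$ theta constants. This was known up to degree $3$ and is false in degree $5$. We also show that the forms of odd weight are linear in the Jacobian determinants of odd theta functions, with polynomials in the theta constants as coefficients. An explicit finite set of generators for the graded ring of Siegel modular forms of degree $4$ follows.
\end{abstract}

\subjclass[2020]{11F46, 11F27, 14K25, 11H56}
\keywords{Siegel modular forms, theta constants, generators, unimodular lattices}

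\maketitle

\section{Introduction and main results}

Fix $g\geq 1$ and write $\bfR_g=\bigoplus_k\bfR_{g,k}$ for the graded ring of Siegel modular forms for $\Gamma_g=\Sp_{2g}(\Z)$. In the degrees where this ring has been described, theta constants are enough to build it. This is classical for $g=1$, and is due to Igusa~\cite{Igu64b} for $g=2$ and to Tsuyumine~\cite{Tsu86} for $g=3$. In degree $3$, Runge~\cite{Run93} gave a second description by theta constants of second order, Lercier and Ritzenthaler~\cite{LR19} brought the number of generators down to $19$, and Cl\'ery and van der Geer~\cite{CvdG26} recently recovered this number by invariant theory. In every degree, Igusa's fundamental lemma~\cite{Igu64a} obtains the modular forms from the theta constants by taking an integral closure. Salvati Manni~\cite{SM85} showed that this closure cannot be omitted when $g\geq5$.

The case $g=4$ has remained undecided, and it is recorded as open in~\cite[Sec.~2]{LR19}. The dimensions of the spaces $\bfR_{4,k}$ are known~\cite{Tai17}, and the first weights have been studied in detail~\cite{FO01,OPY08,PY07}. Oura and Salvati Manni~\cite{OSM08} proved that Runge's description does not extend: theta constants of second order miss forms of infinitely many even weights.

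We settle the question in even weight, and describe the forms of odd weight as well. Let $\theta_m$ be the theta constants of degree $4$, and let $D(m_1,\ldots,m_4)$ be the Jacobian determinant at the origin of four odd theta functions. We prove in Theorem~\ref{th:main} that
\[
\bfR_{4,k}\subset\C[\theta_m]\quad(k\text{ even}),\qquad\quad
\bfR_{4,k}\subset\sum_{m_1,\ldots,m_4}D(m_1,\ldots,m_4)\,\C[\theta_m]\quad(k\text{ odd}).
\]
Thus Tsuyumine's way of producing modular forms, by summing monomials over an orbit, gives the whole ring in degree $4$. This leads to an explicit finite set of generators (Corollary~\ref{cor:gen}). All forms of degree $5$ have even weight, so the first inclusion fails in the next degree. Our generating set is far from minimal, and we do not decide whether the determinants can be avoided in odd weight.

The proofs in degree $3$ rest on a concrete model, namely binary octics, ternary quartics or a hypersurface in $\mathbb P^7$. We use no such model, and no computer calculation. We work with cusp forms for Igusa's group $\Gamma_4(2,4)$ and proceed in three steps. A vanishing theorem first shows that every cusp form of weight larger than $9$ is obtained from those of weight $9$ by multiplication with theta constants of second order (Proposition~\ref{prop:division}). The doubling method then expresses the cusp forms of weight $9$ by theta series of unimodular lattices of rank $18$ or $16$ (Proposition~\ref{prop:basis}). This step follows the work on the basis problem~\cite{Boc83,BKS08} and on theta lifts~\cite{Li92}. Finally, there are few unimodular lattices in these ranks. Most contain an orthogonal frame of roots, and their theta series visibly have the required shape. For the five others, we use linear relations between theta series of neighbouring lattices (Proposition~\ref{prop:good}).

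\section{Review of theta constants and theta series}

\subsection{Theta functions and theta constants}

We refer to~\cite{Igu72,Run93,FSM26} for this subsection. Let $\HH_g$ be the Siegel upper half-space, and let $\Gamma_g(\ell)$ and $\Gamma_g(\ell,2\ell)$ be the usual congruence subgroups. An element $\gamma=\begin{psmallmatrix}\mathtt A&\mathtt B\\ \mathtt C&\mathtt D\end{psmallmatrix}$ acts in weight $k$ by $(F|\gamma)(\tau)=\det(\mathtt C\tau+\mathtt D)^{-k}F(\gamma\tau)$.

\begin{definition}
For $m=(a,b)\in\{0,1\}^{2g}$, $z\in\C^g$ and $\tau\in\HH_g$, put
\[
\theta_m(z,\tau)=\sum_{u\in a+2\Z^g}\exp\big(i\pi\,u\,\tau\tp u/4+i\pi\,u\cdot(z+b/2)\big).
\]
The \emph{theta constants} are the functions $\theta_m=\theta_m(0,\tau)$. The \emph{theta constants of second order} are the functions $f_a=\theta_{(a,0)}(0,2\tau)$, for $a\in\F_2^g$. When $g=4$, we put
\[
D(m_1,\ldots,m_4)=\det\Big(\frac{\partial\theta_{m_i}}{\partial z_j}(0,\tau)\Big)_{1\leq i,j\leq4}.
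\]
\end{definition}

For $g=4$ there are $136$ non-zero theta constants, of weight $1/2$. The determinant $D(m_1,\ldots,m_4)$ has weight $3$, and is zero unless the four theta functions are odd in $z$. We set
\[
\bfT=\C[\theta_m],\qquad \bfD=\sum_{m_1,\ldots,m_4}D(m_1,\ldots,m_4)\,\bfT,
\]
and write $\bfT_k$, $\bfD_k$ for the parts of weight $k$. For integral $k$, the transformation formula shows that $\Gamma_4$ permutes, up to roots of unity, the monomials that span $\bfT_k$ and $\bfD_k$. The subgroup $\Gamma_4(4,8)$ fixes them.

By the addition formula, the products $f_af_b$ span the same space as the squares $\theta_m^2$. In particular the $f_a$ have no common zero on the Satake compactification. Let $V_g$ be the space spanned by the $f_a$, with the Hermitian product for which they form an orthonormal basis. The action of $\Gamma_g$ in weight $1/2$, which is defined up to sign, preserves $V_g$ and is unitary. The elements that act by scalars are those of $\Gamma_g(2,4)$. The quotient $\Gamma_g(2)/\Gamma_g(2,4)\simeq\F_2^{2g}$ acts, up to scalars, by the \emph{Heisenberg operators}
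\begin{equation}\label{eq:heis}
f_a\longmapsto(-1)^{s\cdot a}f_{a+t},\qquad s,t\in\F_2^g.
\end{equation}

\subsection{Siegel modular forms}

On $\Gamma_g(2,4)$, all the $f_a$ have the same automorphy factor $j(\gamma,\tau)$. Its square is $\chi(\gamma)\det(\mathtt C\tau+\mathtt D)$, where $\chi(\gamma)=(-1)^{\tr(\mathtt D-1)/2}$. For $n\in\Z$ and $\varepsilon\in\{0,1\}$, let $A_n^\varepsilon$ be the space of modular forms satisfying
\[
F(\gamma\tau)=\chi(\gamma)^\varepsilon\,j(\gamma,\tau)^n\,F(\tau)\qquad\text{for all }\gamma\in\Gamma_g(2,4),
\]
and let $S_n^\varepsilon$ be its subspace of cusp forms. These forms have weight $n/2$, and both spaces are stable under $\Gamma_g$. We have $\bfR_{g,k}\subset A_{2k}^\varepsilon$ with $\varepsilon\equiv k\bmod2$. The Siegel operator is denoted by $\Phi$.

\begin{theorem}[Runge~\cite{Run93}]\label{th:runge}
For $g\leq3$, the ring $\bigoplus_nA_n^0$ is generated by the $f_a$. They satisfy no relation of degree less than $16$.
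\end{theorem}

From now on $A_n^\varepsilon$ and $S_n^\varepsilon$ refer to $g=4$, and $V=V_4$. A modular form of degree $4$ and weight less than $2$ is singular, that is, its Fourier coefficients of rank $4$ vanish~\cite{Fre91}. This has the following consequence.

\begin{lemma}\label{lem:low}
For all $n$ we have $A_n^1=S_n^1$. For $0\leq n\leq3$, the space $A_n^1$ is zero and the map $\Sym^nV\to A_n^0$ is an isomorphism.
\end{lemma}

\begin{proof}
The element $\mathrm{diag}(1,1,1,-1,1,1,1,-1)$ has $j=1$ and $\chi=-1$, and it fixes the block diagonal matrices along which $\Phi$ is computed. So $\Phi$ kills the $\Gamma_4$-stable space $A_n^1$. This proves both assertions about $A_n^1$.

Let $F\in A_n^0$ with $n\leq3$. For a primitive sublattice $N\subset\Z^4$ of rank at most $3$, let $F_N$ be the part of the Fourier series of $F$ indexed by the matrices whose rows lie in $N\otimes\Q$. After a change of basis of $\Z^4$, it is an iterated image of $F$ under $\Phi$. By Theorem~\ref{th:runge}, $F_N=p_N(f_a)_N$ for a unique form $p_N$ of degree $n$ in the variables indexed by $a\in N/2N$. The matrices of $\GL_4(\Z)$ congruent to $1$ modulo $2$ fix $F$ and the $f_a$, and permute transitively the $N$ with a given reduction. So $p_N$ depends only on $N/2N$, and by uniqueness the $p_N$ are compatible with inclusions. Since a monomial of degree $n$ involves at most three variables, exactly one form $p$ of degree $n$ specializes to all the $p_N$. The singular form $F-p(f_a)$ has no Fourier coefficient of rank at most $3$, so it is zero.
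\end{proof}

\subsection{Theta series of unimodular lattices}

All lattices over $\Z$ are positive definite. The \emph{norm} of a vector $v$ is $\ip vv$, and a \emph{root} is a vector of norm $2$. Let $U$ be a unimodular lattice, odd or even, of rank $n\in\{16,18\}$, and let $E(U)$ be the space of complex functions on $(U/2U)^4$. For $x=(x_1,\ldots,x_4)\in U^4$, we denote the Gram matrix by $\ip xx$.

\begin{definition}
The \emph{theta series of $U$} are the modular forms of weight $9$
\[
\Theta_{U,\varphi,P}(\tau)=\sum_{x\in U^4}\varphi(x)\,P(x)\exp\big(i\pi\tr(\ip xx\,\tau)/2\big),\qquad\varphi\in E(U),
\]
where $P=1$ if $n=18$, and $P$ is a linear form in $x_1\wedge\cdots\wedge x_4$ if $n=16$.
\end{definition}

Let $W=U\otimes\Q$, and let $\psi$ be the standard character of $\A/\Q$. We denote by $\omega=\bigotimes\omega_v$ the Weil representation of $\Sp_8(\A)\times\Or(W)(\A)$ on the Schwartz space $\mathcal S(W(\A)^4)$, attached to $\psi$ and to the quadratic form $\ip vv/4$. For the associated bilinear form, the dual of $U$ is $2U$. So $E(U)$, seen as a subspace of $\mathcal S(W(\Q_2)^4)$, is a unitary representation of $\Sp_8(\Z_2)$, and
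\begin{equation}\label{eq:equiv}
\Theta_{U,\varphi,P}\,|\,\gamma=\Theta_{U,\,\omega_2(\gamma^{-1})\varphi,\,P}\qquad\text{for }\gamma\in\Gamma_4.
\end{equation}

\section{Generators for cusp forms of level $(2,4)$}

\subsection{Reduction to weight $9$}

Let $X$ be a smooth projective toroidal compactification of $X^\circ=\Gamma_4(4,8)\backslash\HH_4$ on which $\Gamma_4$ acts, and whose boundary $\Delta$ has normal crossings~\cite{AMRT}. It has dimension $10$. The $f_a$ define a morphism $X\to\mathbb P^{15}$, and we let $L$ be the pull-back of $\mathcal O(1)$. The finite group $G=\Gamma_4(2,4)/\Gamma_4(4,8)$ acts on $L$ in such a way that the $f_a$ are invariant. The square of $L$ is the determinant of the Hodge bundle twisted by $\chi$. So $L$ is nef and big, and by~\cite{Mum77} there is an equivariant isomorphism
\begin{equation}\label{eq:can}
K_X(\Delta)\simeq L^{10}\otimes\chi.
\end{equation}
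By the Koecher principle, the $\chi^\varepsilon$-isotypic parts of $H^0(X,L^n)$ and $H^0(X,L^n(-\Delta))$ are $A_n^\varepsilon$ and $S_n^\varepsilon$.

\begin{lemma}\label{lem:vanishing}
We have $H^i(X,L^d)=0$ whenever $1\leq i\leq9$ and $i+d\leq2$.
\end{lemma}

\begin{proof}
For $d<0$ this is the Kawamata--Viehweg theorem. For $d=0$ it follows from Hodge symmetry, because $X^\circ$ carries non-zero holomorphic $i$-forms only for $i\in\{0,4,7,9,10\}$, by~\cite{Wei83}. It remains to treat $H^1(X,L)$. Let $\alpha$ be a smooth $\bar\partial$-closed $(0,1)$-form on $X$ with values in $L$. We give $X^\circ$ the invariant metric and $L$ the Petersson metric.

We first check that $\alpha$ is square integrable. A Siegel set has relatively compact image in the toric chart of $X$ at the corresponding zero-dimensional cusp, and the coordinates of this chart are exponentials of linear forms in $\tau$. So on a Siegel set the coefficients of $\alpha$ in the $d\bar\tau_{ij}$ are bounded. If $1\ll y_1\ll\cdots\ll y_4$ are the diagonal entries of $\im\tau$, this gives $|\alpha|^2\ll y_4^2\,(y_1y_2y_3y_4)^{1/2}$. After integration in the other coordinates, the invariant measure is bounded by a multiple of $\prod y_i^{-1-i}dy_i$. The integral of $y_4^2\prod y_i^{-1/2-i}$ converges, as required.

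Next we show that the Dolbeault Laplacian $\square$ on $L$-valued $(0,1)$-forms has a spectral gap. These forms correspond to functions on the metaplectic group of $K$-type $\mu=\det^{1/2}\otimes(\Sym^2\C^4)^\vee$, where $K$ is the double cover of $\mathrm U(4)$. Let $\Omega$ be the Casimir operator, $\rho$ the half-sum of the positive roots, and $\rho_c=(\frac32,\frac12,-\frac12,-\frac32)$ that of the compact ones. By the formula of Okamoto and Ozeki~\cite{OO67}, $\square$ is a positive multiple of
\[
|\lambda|^2-|\rho|^2-\Omega,\qquad\text{where }\lambda=(\tfrac12,\tfrac12,\tfrac12,\tfrac12)-(1,2,3,4)\text{ and }|\lambda|^2=21.
\]
Parthasarathy's inequality~\cite{Par72} states that $\Omega+|\rho|^2\leq|\sigma+\rho_c|^2$ on the smooth vectors of type $\mu$ of any unitary representation, for every highest weight $\sigma$ in the tensor product of $\mu$ with the spin module. The spin module is $\det^{-5/2}\otimes\bigwedge^\bullet\Sym^2\C^4$. It contains $\det^{-3/2}\otimes\Sym^4\C^4$, since $(5,1,1,1)$ is a highest weight of $\bigwedge^4\Sym^2\C^4$. By contraction we may take $\sigma=(1,-1,-1,-1)$, and then $|\sigma+\rho_c|^2=15<21$. Hence $\square\geq c>0$ on forms with compact support. As the metric is complete, $\alpha=\bar\partial\beta$ for a smooth square integrable section $\beta$ of $L$ on $X^\circ$.

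Finally, near a point of $\Delta$, write $\alpha=\bar\partial\beta_0$ with $\beta_0$ smooth. Then $\beta-\beta_0$ is holomorphic outside $\Delta$, and square integrable by the estimate above. Up to powers of logarithms, the weight in this integral is $|z_1\cdots z_r|^{-2}$, where $z_1\cdots z_r=0$ is an equation of $\Delta$~\cite{Mum77}. So $\beta-\beta_0$ is square integrable for the Lebesgue measure, and it extends holomorphically. Thus $\beta$ is smooth on $X$, and the class of $\alpha$ is zero.
\end{proof}

The usual Koszul argument for Castelnuovo--Mumford regularity now gives the reduction.

\begin{proposition}\label{prop:division}
For $n\geq19$ and $\varepsilon\in\{0,1\}$, we have $S_n^\varepsilon=\sum_af_a\,S_{n-1}^\varepsilon$.
\end{proposition}

\begin{proof}
The Koszul complex of the $f_a$ is exact on $X$. Twisting it by $L^n(-\Delta)$ and taking $\chi^\varepsilon$-isotypic parts, we get a spectral sequence that abuts to zero, with
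\[
E_1^{-p,q}=\textstyle\bigwedge^pV\otimes H^q(X,L^{n-p}(-\Delta))^{\chi^\varepsilon}.
\]
We must show that $E_2^{0,0}=0$. It is enough to show that $E_2^{-q-1,q}=0$ for $1\leq q\leq10$.

By Serre duality and~\eqref{eq:can}, the space $H^q(X,L^{n-q-1}(-\Delta))$ is dual to $H^{10-q}(X,L^{q+11-n})$. For $q\leq9$ it vanishes by Lemma~\ref{lem:vanishing}, since $21-n\leq2$. The row $q=10$ is dual to the Koszul complex with terms $\bigwedge^pV^\vee\otimes A_{p+10-n}^{1-\varepsilon}$. For $p=10,11,12$, the index $p+10-n$ is at most $3$. By Lemma~\ref{lem:low}, these three terms are zero if $\varepsilon=0$. If $\varepsilon=1$, they are three consecutive terms of the complex $\bigwedge^\bullet V^\vee\otimes\Sym V$, which is exact except at $p=16$. In both cases $E_2^{-11,10}=0$.
\end{proof}

\subsection{Cusp forms in terms of theta series}

Fix $\varepsilon$ and put $n=18-2\varepsilon$. The elements of $S_{18}^\varepsilon$ are the cusp forms of weight $9$ and character $\chi^{1-\varepsilon}$ for $\Gamma_4(2,4)$. Since $\theta_0^2$ is an eigenform for $\Gamma_4(2)$, the character $\chi$ extends to this group. Hence $S_{18}^\varepsilon$ is a direct sum of eigenspaces $S(\eta)$, where $\eta$ runs through the $256$ characters of $\Gamma_4(2)$ that extend $\chi^{1-\varepsilon}$. We also view $\eta$ as a character of the closure $K(2)$ of $\Gamma_4(2)$ in $\Sp_8(\Z_2)$, normalized so that $K(2)$ acts by $\eta$ on the adelic lifts of the forms in $S(\eta)$.

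Over $\Q_2$, the space $W$ contains eight hyperbolic planes. This is the stable range in the sense of Howe, and it lets us choose a very simple test function at the prime $2$.

\begin{lemma}\label{lem:test}
For each $\eta$, there are a unimodular lattice $U$ of rank $n$ and a unit vector $\varphi_2\in E(U)$ such that $\ip{\omega_2(\gamma)\varphi_2}{\varphi_2}$ equals $\eta(\gamma)$ for $\gamma\in K(2)$, and equals $0$ for all other $\gamma\in\Sp_8(\Q_2)$.
\end{lemma}

\begin{proof}
Consider a hyperbolic plane over $\Q_2$, with isotropic basis $e,e'$ and $\ip e{e'}=1$. The partial Fourier transform
\[
\widehat\varphi(x,y)=\int_{\Q_2^4}\varphi(ue+xe')\,\psi_2(u\cdot y/2)\,du
\]
identifies its Weil representation with the linear action of $\Sp_8(\Q_2)$ on $\mathcal S(\Q_2^8)$. The plane contains the unimodular lattices $H_0=\Z_2e+\Z_2e'$ and $H_1=\Z_2e+\Z_2(e'+e/2)$. For $w\in\F_2^8$, let $\mathbf 1_w$ be the characteristic function of $w+2\Z_2^8$. The transform of $E(H_0)$ is spanned by the $\mathbf 1_w$, and that of $E(H_1)$ by the functions $\mathbf 1'_w=\psi_2(x\cdot y/4)\,\mathbf 1_w$. The group $K(2)$ fixes $\mathbf 1_w$. It acts on $\mathbf 1'_w$ by the character $1+2N\mapsto(-1)^{[w,wN]}$, where $[\ ,\ ]$ is the symplectic form. As $w$ varies, these are all the characters of $\Gamma_4(2)/\Gamma_4(2,4)$.

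Let $n=16$, and let $w_1,\ldots,w_8$ be a basis of $\F_2^8$. If $\eta$ is trivial, we take $U=E_8^2$, whose completion is $H_0^8$, and $\varphi_2=\mathbf 1_{w_1}\otimes\cdots\otimes\mathbf 1_{w_8}$. Otherwise we choose the basis so that $w_8$ gives the character $\eta$. We then take $U=\Z^{16}$, whose completion is $H_0^7\oplus H_1$, and replace the last factor by $\mathbf 1'_{w_8}$. If the matrix coefficient does not vanish at $\gamma$, then $\gamma$ sends a lift of $(w_i)$ to a lift of $(w_i)$. Both lifts are bases of $\Z_2^8$, so $\gamma\in K(2)$. It remains to normalize $\varphi_2$.

For $n=18$, we add $\Z^2$ to $U$. We multiply $\varphi_2$ by the $K(2)$-eigenvector of $E(\Z^2)$ that gives $\theta_0^2$, whose character extends $\chi$.
\end{proof}

\begin{proposition}\label{prop:basis}
Every form in $S_{18}^\varepsilon$ is a linear combination of theta series of unimodular lattices of rank $18-2\varepsilon$.
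\end{proposition}

\begin{proof}
Fix $\eta$, and let $U$ and $\varphi_2$ be as in Lemma~\ref{lem:test}. For odd $p$, let $\varphi_p$ be the characteristic function of $(U\otimes\Z_p)^4$. Let $\varphi_\infty(x)=P(x)\exp(-\pi\tr\ip xx/2)$ with $P\neq0$, and let $\vartheta(\gamma,h)$ be the theta kernel attached to $\varphi=\bigotimes\varphi_v$. For each $h\in\Or(W)(\A)$, the function $\vartheta(\cdot,h)$ is the adelic lift of a theta series of the unimodular lattice $hU$. So for $F\in S(\eta)$, the form
\[
\mathcal TF=\int_{\Or(W)(\Q)\backslash\Or(W)(\A)}\ip F{\vartheta(\cdot,h)}\,\vartheta(\cdot,h)\,dh
\]
is a linear combination of such series. Here the bracket is the Petersson product. The space $S(\eta)$ is spanned by forms $F$ that lie in an irreducible cuspidal representation $\pi$ of $\Sp_8(\A)$. We show that $\mathcal TF$ is then a non-zero multiple of $F$.

Put $s_0=(n-9)/2$. By the Siegel--Weil formula for anisotropic spaces~\cite{KR88}, the kernel of the integral operator $\mathcal T$ is a non-zero multiple of the value at $s_0$ of a Siegel Eisenstein series on $\Sp_{16}$, restricted to $\Sp_8\times\Sp_8$. For $\re s$ large, the doubling identity~\cite{PSR87,Li92} unfolds the integral of this series against $F$ into
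\[
\int_{\Sp_8(\A)}\ip\varphi{\omega(\gamma)\varphi}\,\|\gamma\|^{s_0-s}\,\pi(\gamma)F\,d\gamma.
\]
The height $\|\gamma\|$ is a product of local heights, which are at least $1$, and equal to $1$ on the maximal compact subgroups. The integral is a product of local operators, which we examine in turn.

At the prime $2$, Lemma~\ref{lem:test} shows that the operator multiplies $F$ by the volume of $K(2)$.

At infinity, $\varphi_\infty$ is a lowest weight vector of weight $9$, because $P$ is pluriharmonic. It therefore generates a copy of $\pi_\infty$, which is an integrable discrete series since $9>2g$. The integral converges for $\re s\geq s_0$. By Schur orthogonality, it multiplies $F$ by a positive number at $s=s_0$.

The odd primes multiply $F$ by
\[
\frac{L^{(2)}(s+\frac12,\pi\otimes\chi_W)}{L^{(2)}(s+\frac92,\chi_W)\,\prod_{i=1}^4\zeta^{(2)}(2s+9-2i)}.
\]
Here $\chi_W$ is the quadratic character of $W$, the numerator is the twisted standard $L$-function, and all Euler products are over the odd primes. By the bounds of Duke, Howe and Li~\cite{DHL92}, the standard Euler product of a Siegel cusp form of degree $g\geq2$, taken over the unramified primes, converges absolutely for $\re s>2g/3+1$. Since $s_0+\frac12\geq4>\frac{11}3$, the quotient is holomorphic and non-zero at $s_0$.
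\end{proof}

\section{From theta series to theta constants}

\subsection{Lattices with a frame}

Put $\bfB=\bfT_9$ if $n=18$, and $\bfB=\bfD_9$ if $n=16$. We call a unimodular lattice of rank $n$ \emph{good} if all its theta series lie in $\bfB$. Our aim is to prove that every such lattice is good. A \emph{frame} is a set of $n$ pairwise orthogonal roots.

\begin{lemma}\label{lem:frame}
A unimodular lattice of rank $n$ with a frame is good.
\end{lemma}

\begin{proof}
Let $r_1,\ldots,r_n$ be a frame of $U$. Every $x\in U^4$ can be written $\frac12\sum u_i\otimes r_i$ with $u_i\in\Z^4$, and the exponential in $\Theta_{U,\varphi,P}$ becomes $\prod_i\exp(i\pi\,u_i\,\tau\tp u_i/4)$. The function $\varphi$, extended by zero, depends only on the $u_i$ modulo $4$. The functions on $(\Z/4\Z)^4$ are spanned by the functions $u\mapsto\exp(i\pi\,u\cdot b/2)$ restricted to a class $a+2\Z^4$, and these are the coefficients that occur in $\theta_{(a,b)}$. If $P=1$, the series is therefore a combination of products of $18$ theta constants. If $n=16$, then $P$ is a combination of determinants $\det(u_{i_1},\ldots,u_{i_4})$. Each of them gives Jacobian determinants multiplied by $12$ theta constants.
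\end{proof}

A unimodular lattice is the orthogonal sum of some $\Z^j$ and of a lattice without vectors of norm $1$. In rank at most $18$, the latter is determined by its root system $R$, which has full rank~\cite[Chap.~16]{CS99}. We denote it by $R^+$. The list is given in Table~\ref{tab:lattices}.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c|c|c|c|c|c|}
Rank & 8 & 12 & 14 & 15 & 16 & 17 & 18\\\hline
With a frame & $E_8$ & $D_{12}$ & $E_7^2$ & & $E_8^2,\ D_{16},\ D_8^2$ & & $D_{10}E_7A_1,\ D_6^3$\\\hline
Without & & & & $A_{15}$ & & $A_{11}E_6$ & $A_{17}A_1,\ A_9^2$\\\hline
\end{tabular}\medskip
\caption{Non-zero unimodular lattices of rank at most $18$ without vectors of norm~$1$}
\label{tab:lattices}
\end{table}

As $\Z^2$ has a frame, Lemma~\ref{lem:frame} leaves five lattices in ranks $16$ and $18$:
\begin{equation}\label{eq:five}
A_{15}^+\oplus\Z,\qquad A_{15}^+\oplus\Z^3,\qquad(A_{11}E_6)^+\oplus\Z,\qquad(A_{17}A_1)^+,\qquad(A_9^2)^+.
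\end{equation}

\subsection{Relations between neighbours}

Let $M$ be the orthogonal complement in $E(U)$ of the space of those $\varphi$ for which $\Theta_{U,\varphi,P}\in\bfB$ for all $P$. The lattice $U$ is good if and only if $M=0$. By~\eqref{eq:equiv}, $M$ is stable under $\Sp_8(\Z_2)$. If $n=18$, its elements are invariant under every automorphism $\sigma$ of $U$, since $\varphi-\varphi\circ\sigma$ has zero theta series.

Let $v\in U\setminus2U$ have norm divisible by $4$. Kneser's \emph{neighbour}~\cite{Kne57}
\[
U^v=\{x\in U:\ip xv\in2\Z\}+\Z\,v/2
\]
is again unimodular. We say that a class in $U/2U$ is \emph{good} if it contains such a $v$ for which $U^v$ is good. Suppose this is the case, and let $c\in(U/2U)^4$ be orthogonal to $v$ modulo $2$. The characteristic function of $c+\F_2^4\otimes v$ belongs to both $E(U)$ and $E(U^v)$, so its theta series lie in $\bfB$. Therefore
\begin{equation}\label{eq:relation}
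\sum_{t\in\F_2^4}\varphi(c+t\otimes v)=0\qquad\text{for all }\varphi\in M.
\end{equation}

Assume that $M\neq0$. Averaging $|\varphi(c)|^2$ over an orthonormal basis of $M$ gives a probability distribution on the points $c=(c_1,\ldots,c_4)$ of $(U/2U)^4$. It is invariant under $\GL_4(\F_2)$. We write $\E$ for the expectation, and put $y=c_1$. We will reach a contradiction by a linear programming argument, in the manner of Delsarte~\cite{Del73} and of the bounds for quantum codes~\cite{Rai99}. The constraints are the following.

\begin{lemma}\label{lem:moments}
If the class of $v$ is good, then $\E\,(-1)^{\ip yv}=-1/255$. If $n=18$ and $v$ is a root, then $\E\,(-1)^{\ip yv}=15/255$.
\end{lemma}

\begin{proof}
Let $v$ have even norm. For $w=(t,s)\in\Z_2^8$, the element $w\otimes v$ of the Heisenberg group acts on $E(U)$ by
\[
T_w\varphi(c)=(-1)^{s\cdot\ip cv+(s\cdot t)\ip vv/2}\,\varphi(c+t\otimes v).
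\]
This operator depends only on $w$ modulo $2$. By the defining property of the Weil representation, conjugation by $\Sp_8(\Z_2)$ permutes the $T_w$ through the linear action on $w$. So the $255$ operators with $w\neq0$ are conjugate. Let $\Pi$ be the orthogonal projection onto $M$. Computing with $t=0$ and $s=(1,0,0,0)$, we find
\[
\sum_{w\in\F_2^8}\tr(\Pi\,T_w)=\big(1+255\;\E\,(-1)^{\ip yv}\big)\dim M.
\]
On the other hand, summation over $s$ gives $\sum_wT_w\varphi(c)=16\sum_t\varphi(c+t\otimes v)$, where $t$ runs through the solutions of $t\,\ip vv/2\equiv\ip cv\bmod2$. For $\varphi\in M$ and a good class, this is zero by~\eqref{eq:relation}. For a root, there is one solution, and $c+t\otimes v$ is the image of $c$ under the reflection in $v$. The sum is then $16\,\varphi(c)$.
\end{proof}

\begin{lemma}\label{lem:14}
Let $\Lambda\subset U$ be an even sublattice of rank $14$ whose determinant is $\pm1$ modulo $8$. If all the non-zero classes of $\Lambda/2\Lambda$ of norm divisible by $4$ are good, then $U$ is good.
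\end{lemma}

\begin{proof}
The space $Z=\Lambda/2\Lambda$ is an orthogonal summand of $U/2U$. The quadratic form $q(v)=\ip vv/2\bmod2$ is non-degenerate and split on $Z$. For $c\in(U/2U)^4$, let $c':\F_2^4\to Z$ be the linear map defined by the projections of the $c_i$.

Suppose that $q\circ c'$ vanishes on a plane. The image of this plane lies in a totally singular subspace of $Z$ of dimension $7$. That subspace contains a subspace $Y$ of dimension $5$ orthogonal to $c$. Let $\varphi\in M$. By~\eqref{eq:relation}, the function $u\mapsto\varphi(c+u)$ on $Y^4$ has sum zero on each coset of $\F_2^4\otimes v$, for each non-zero $v\in Y$. A character of $Y^4$ is given by four linear forms on $Y$, and these vanish at a common $v\neq0$. So all the Fourier coefficients of the function are zero, and $\varphi(c)=0$.

Now assume that $M\neq0$. A quadratic form on $\F_2^4$ that vanishes on no plane is non-degenerate and non-split, so it takes the value $1$ at $10$ of the $15$ non-zero vectors. By invariance under $\GL_4(\F_2)$, the projection $y'$ of $y$ to $Z$ is never zero, and $q(y')=1$ with probability $2/3$. For $y'\neq0$, we have the Gauss sum
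\[
\sum_{v\in Z,\ q(v)=0}(-1)^{\ip{y'}v}=2^6\,(-1)^{q(y')}.
\]
The expectation of the right side is $-64/3$. The left side has $2^{13}+2^6=8256$ terms, and by Lemma~\ref{lem:moments} its expectation is $1-8255/255<-31$. This is a contradiction.
\end{proof}

\subsection{Lattices without a frame}

We treat the lattices~\eqref{eq:five} in order. We realize $A_l$ as the lattice of vectors of $\Z^{l+1}$ with sum zero. A class of $A_l/2A_l$ is determined by the set of odd coordinates, whose cardinality is even and will be called its \emph{size}. A class of size $2h$ contains a sum of $h$ orthogonal roots. The same holds in a sum of such lattices. Exponents on coordinates denote repetition.

\subsubsection*{The lattices $A_{15}^+\oplus\Z^j$, for $j=1,3$}
If $v\in A_{15}^+$ has norm $4$, then $U^v$ contains $\Z^j\oplus\Z\,v/2\simeq\Z^{j+1}$. The complement has rank $14$, so $U^v$ has a frame by Table~\ref{tab:lattices}, and the class of $v$ is good.

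We apply Lemma~\ref{lem:14} to $\Lambda=A_{14}\subset A_{15}$, of determinant $15$. The classes to consider have size $4$, $8$ or $12$. Those of size $4$ are good. The lattice $A_{15}^+$ contains $u=\big((\frac14)^{12},(-\frac34)^4\big)$, and the vector
\[
u'=2u+\big(0^8,(-1)^4,1^4\big)=\big((\tfrac12)^8,(-\tfrac12)^8\big)
\]
has norm $4$. Permuting the coordinates, we see that the classes of size $8$ are good. Adding $2u'$ turns a class of size $12$ into one of size $4$. So both lattices are good.

\subsubsection*{The lattice $(A_{11}E_6)^+\oplus\Z$}
If $v\in(A_{11}E_6)^+$ has norm $4$, then $U^v$ contains $\Z^2$. So $U^v$ has a frame or is $A_{15}^+\oplus\Z^3$, and the class of $v$ is good.

In $A_{11}/2A_{11}$ there are $66$ classes of size $2$ and $495$ of size $4$. In $E_6/2E_6$ the non-zero classes are $36$ classes of roots and $27$ classes of vectors of norm $4$. Let $a_2$, $a_4$, $b_2$, $b_4$ be the sums of $(-1)^{\ip yv}$ over these four sets. The $495$ classes and the $27$ classes are good, and so are the $66\cdot36$ sums of a root of $A_{11}$ and a root of $E_6$.

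The group $(A_{11}E_6)^+/(A_{11}\oplus E_6)$ has order $6$. An element of order $3$ is represented by the vector $v=\big((\frac13)^8,(-\frac23)^4\big)+z$ of norm $4$, where $z$ is a vector of norm $4/3$ in the dual of $E_6$. The element of order $2$ is represented by $\big((\frac12)^6,(-\frac12)^6\big)$, so the class of size $12$ is zero in $U/2U$. Hence $v\equiv3v$ is the sum of a class of size $4$ and of the class of $3z$. The latter is one of the $27$ classes, as $3z$ has norm $12$. The Weyl group is transitive on the $495\cdot27$ sums of this kind, so they are all good.

If $M\neq0$, Lemma~\ref{lem:moments} now gives the following values.
\[
\begin{array}{c|c|c|c|c|c|c|}
 & a_2 & b_2 & a_2b_2 & a_4 & b_4 & a_4b_4\\\hline
255\;\E & 990 & 540 & -2376 & -495 & -27 & -13365\\\hline
\end{array}
\]
It follows that
\begin{equation}\label{eq:lp}
255\;\E\,\big[\,4\,(a_2-2)(b_2-4)+3\,(a_4+17)(b_4+5)\,\big]=-4\cdot5376+3\cdot5376<0.
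\end{equation}

Let us list the possible values of these sums. On $A_{11}/2A_{11}$, the linear form $\ip y\cdot$ is the sum of the coordinates in a set $J$, defined up to complement. The cardinality of $J$ is even, because the form vanishes on the class of size $12$. The sums $a_2$ and $a_4$ are the coefficients of $T^2$ and $T^4$ in $(1-T)^{|J|}(1+T)^{12-|J|}$. The sums $b_2$ and $b_4$ depend on the projection $y'$ of $y$ to the non-split quadratic space $E_6/2E_6$. For $y'\neq0$, they satisfy $1+b_4+b_2=0$ and $1+b_4-b_2=-8\,(-1)^{\ip{y'}{y'}/2}$. We obtain
\[
\begin{array}{c|c|c|c|c|}
|J| & 0 & 2 & 4 & 6\\\hline
a_2-2 & 64 & 24 & 0 & -8\\
a_4+17 & 512 & 32 & 0 & 32\\\hline
\end{array}
\qquad\qquad
\begin{array}{c|c|c|c|}
\text{norm of }y' & 0 & 2 & 4\\\hline
b_2-4 & 32 & -8 & 0\\
b_4+5 & 32 & 8 & 0\\\hline
\end{array}
\]
In every case $4\,|a_2-2|\leq3\,(a_4+17)$ and $|b_2-4|=b_4+5$. So the bracket in~\eqref{eq:lp} is never negative. This contradiction shows that the lattice is good.

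\subsubsection*{The lattices $(A_{17}A_1)^+$ and $(A_9^2)^+$}
All other lattices of rank $18$ are now known to be good. These two have no vector of norm $1$, and their root systems are of type $A$. So a neighbour is good as soon as it contains a vector of norm $1$ or a root system $D_4$. The first case occurs if $v$ has norm $4$. The second occurs if $v$ is a sum of four orthogonal roots, because these roots and $v/2$ generate a lattice $D_4$ in $U^v$. Thus the classes of size $4$ and $8$ are good.

For $(A_{17}A_1)^+$, we take $\Lambda=A_{14}\subset A_{17}$. The lattice contains the vector $v=\big((\frac13)^{12},(-\frac23)^6\big)$ of norm $4$, and $v\equiv3v$ has size $12$. So the classes of size $12$ are good, and Lemma~\ref{lem:14} applies.

For $(A_9^2)^+$, we take $\Lambda=A_8\oplus A_6\subset A_9\oplus A_9$, of determinant $63$. The element of order $2$ of $(A_9^2)^+/A_9^2$ is represented by a vector whose $20$ coordinates are $\pm\frac12$. So every class of size $12$ is equal in $U/2U$ to a class of size $8$, and Lemma~\ref{lem:14} applies again.

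\medskip
We have proved the following result.

\begin{proposition}\label{prop:good}
Every unimodular lattice of rank $16$ or $18$ is good.
\end{proposition}

With Proposition~\ref{prop:basis}, this gives $S_{18}^0\subset\bfT_9$ and $S_{18}^1\subset\bfD_9$. By Proposition~\ref{prop:division}, we have $S_{2k}^\varepsilon=\sum f_af_b\,S_{2k-2}^\varepsilon$ for $k\geq10$, and the products $f_af_b$ lie in $\bfT_1$. An induction on $k$ gives the following theorem.

\begin{theorem}\label{th:level}
For every integer $k\geq9$, we have $S_{2k}^0\subset\bfT_k$ and $S_{2k}^1\subset\bfD_k$.
\end{theorem}

\section{A set of generators for modular forms of degree $4$}

\subsection{Lifting modular forms of degree $3$}

We still have to reach the forms of level one that are not cusp forms.

\begin{lemma}\label{lem:lift}
Let $k$ be even. Every form in $\bfR_{3,k}$ is the image under $\Phi$ of a form in $\bfR_{4,k}\cap\bfT_k$.
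\end{lemma}

\begin{proof}
For $k=0,2,4,6,8$, the space $\bfR_{3,k}$ has dimension $1,0,1,1,1$~\cite{Tsu86}. The powers of $\sum\theta_m^8$ deal with $k=0,4,8$. So we assume that $k=6$ or $k\geq10$.

The group $\Gamma_g$ acts unitarily on $\Sym^{2k}V_g$. Let $I_g$ be the space of invariants, with $I_0=\C$. Evaluation maps $I_4$ into $\bfR_{4,k}\cap\bfT_k$. By Theorem~\ref{th:runge}, it maps $I_3$ onto $\bfR_{3,k}$. We identify $V_{g-1}$ with the fixed space of the involution $\sigma_0:f_a\mapsto(-1)^{a_g}f_a$ of $V_g$. The Siegel operator is induced by the orthogonal projection $\Sym^{2k}V_g\to\Sym^{2k}V_{g-1}$, which we also denote by $\Phi$. It is enough to show that $\Phi:I_4\to I_3$ is surjective.

Let $\Sigma$ be the set of the $2(4^g-1)$ non-scalar involutions proportional to a Heisenberg operator~\eqref{eq:heis}. By Witt's theorem, and since Heisenberg operators can be used to change signs, $\Gamma_g$ is transitive on $\Sigma$ and on the pairs of commuting, non-proportional elements of $\Sigma$. The stabilizer of $\sigma_0$ is generated by $\Gamma_g(2,4)$ and the parabolic subgroup attached to $\Phi$. Indeed, this parabolic subgroup fixes $\sigma_0$, maps onto the stabilizer of a vector in $\Sp_{2g}(\F_2)$, and provides all the Heisenberg operators that commute with $\sigma_0$. As $k$ is even, the stabilizer fixes every $p\in I_{g-1}$. So each $\sigma\in\Sigma$ determines a translate $p_\sigma$ of $p$, which is a polynomial in the vectors fixed by $\sigma$, and
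\[
\Psi_gp=\sum_{\sigma\in\Sigma}p_\sigma\in I_g.
\]

We estimate the products $\ip{p_\sigma}p$. For $\sigma=\sigma_0$ and $\sigma=-\sigma_0$, they are $\|p\|^2$ and $0$. The $4^g-4$ other elements that commute with $\sigma_0$ all give the same value. Using the exchange of the last two coordinates, we see that it is $\|\Phi p\|^2$. The remaining $4^g$ elements anticommute with $\sigma_0$. For these, the projection from the fixed space of $\sigma$ to $V_{g-1}$ has norm $2^{-1/2}$, so $|\ip{p_\sigma}p|\leq2^{-k}\|p\|^2$. Altogether,
\begin{equation}\label{eq:lift}
\ip{\Phi\Psi_gp}p\geq(1-2^{2g-k})\,\|p\|^2+(4^g-4)\,\|\Phi p\|^2,
\end{equation}
where the last term is absent for $g=1$. If $k\geq10$, this shows that $\Phi\Psi_4$ is invertible on $I_3$.

Let $k=6$. For $g\leq3$, the space $I_g\simeq\bfR_{g,6}$ is a line. So for $g\leq4$, the map $\Phi\Psi_g$ is a real scalar $e_g$. For $g\geq2$ and $p\in I_{g-1}$, the invariance of $p$ gives
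\[
e_{g-1}\|p\|^2=\ip{\Psi_{g-1}\Phi p}p=2(4^{g-1}-1)\,\|\Phi p\|^2.
\]
Hence~\eqref{eq:lift} reads $e_g\geq1-2^{2g-6}+2e_{g-1}$, with $e_0=0$. We get $e_1\geq15/16$, $e_2\geq21/8$, $e_3\geq21/4$ and $e_4\geq15/2$. In particular $e_4\neq0$.
\end{proof}

\subsection{The ring of modular forms}

Let $F\in\bfR_{4,k}$. If $k$ is odd, $F$ is a cusp form by Lemma~\ref{lem:low}. If $k$ is even, Lemma~\ref{lem:lift} shows that $F$ differs from a cusp form by an element of $\bfR_{4,k}\cap\bfT_k$. For $k\geq9$, the cusp forms are covered by Theorem~\ref{th:level}. For $k\leq8$, the only cusp forms for $\Gamma_4$ are the multiples of the Schottky form, of weight $8$ (see~\cite{PY07}). This form is proportional to $16\sum\theta_m^{16}-(\sum\theta_m^8)^2$, by~\cite{Igu81}. We arrive at the main result.

\begin{theorem}\label{th:main}
Every Siegel modular form of even weight for $\Sp_8(\Z)$ is a polynomial in the theta constants. Every form of odd weight is a sum of Jacobian determinants $D(m_1,\ldots,m_4)$ multiplied by polynomials in the theta constants. In other words,
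\[
\bfR_{4,k}=\bfT_k^{\,\Gamma_4}\quad\text{for $k$ even},\qquad\quad\bfR_{4,k}=\bfD_k^{\,\Gamma_4}\quad\text{for $k$ odd}.
\]
\end{theorem}

For a monomial $F$ of integral weight in $\bfT$ or $\bfD$, let $\mathrm{Tr}(F)$ be the sum of the $F|\gamma$ over $\gamma\in\Gamma_4(4,8)\backslash\Gamma_4$. It is computed by the transformation formula alone, and Theorem~\ref{th:main} shows that these sums span $\bfR_4$. Number the non-zero theta constants $\theta_1,\ldots,\theta_{136}$. Their eighth powers are permuted by $\Gamma_4$, so $\mathrm{Tr}$ is linear over the symmetric polynomials in the $\theta_i^8$. By a classical result of Artin, the monomials $\prod t_i^{d_i}$ with $0\leq d_i<i$ form a basis of $\C[t_1,\ldots,t_{136}]$ over the symmetric polynomials. This gives a finite list.

\begin{corollary}\label{cor:gen}
The ring $\bfR_4$ is generated by the forms $\sum_i\theta_i^{8l}$ with $1\leq l\leq136$, the forms $\mathrm{Tr}\big(\prod\theta_i^{e_i}\big)$ of even weight, and the forms $\mathrm{Tr}\big(D(m_1,\ldots,m_4)\prod\theta_i^{e_i}\big)$ of odd weight, where $0\leq e_i<8i$. The first two families generate the subring of forms of even weight.
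\end{corollary}

\begin{remark}
Because $\bfR_4$ is normal, the ring of $\Gamma_4$-invariant polynomials of even weight in the theta constants is normal too, and its projective spectrum is the Satake compactification of $\Gamma_4\backslash\HH_4$. By~\cite{OSM08}, this is false for the theta constants of second order.
\end{remark}

\begin{remark}
By a formula of Frobenius, $D(m_1,\ldots,m_4)$ lies in $\bfT$ when the four characteristics are azygetic. The determinants that appear in Lemma~\ref{lem:frame} are not all of this kind. This is why our method leaves open whether the forms of odd weight lie in $\bfT$.
\end{remark}

\end{document}
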